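\documentclass[a4paper,12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\init}{\mathrm{init}}
\newcommand{\wt}[1]{\langle #1\rangle}
\newcommand{\hr}{\widehat\rho}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\Gr}{G^{\mathrm r}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\tr}{Tr}

\title[Nonlinear Quantum Landau Damping]{Nonlinear Quantum Landau Damping with Coulomb Repulsion, Uniformly in the Planck Constant}
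\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove nonlinear Landau damping for the Hartree equation on $\R^3$ with the unscreened Coulomb repulsion, with a smallness threshold and decay estimates which do not depend on the Planck constant. The result holds for small analytic perturbations of radial analytic equilibria with a tail $|v|^{-3-\beta}$, $1\le\beta<5/2$, under explicit moment conditions which are void when $\beta<3/2$. The solutions scatter. In the semiclassical limit they converge to solutions of the nonlinear Vlasov--Poisson equation uniformly in time, at the rate $\hbar^2$ for the density and the electric field.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is Landau damping for an electron gas governed by the nonlinear Hartree equation, and its persistence in the semiclassical limit. In classical mechanics, a perturbation $f(t,x,v)$ of a homogeneous equilibrium $\mu(v)$ in a neutralizing background solves the Vlasov--Poisson equation
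\begin{equation}\label{eq:VP}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_v(\mu+f)=0,
\end{equation}
where
\begin{equation}\label{eq:field}
E=-\nabla V,\qquad -\Delta V=\rho=\int_{\R^3}f\dd v .
\end{equation}
Landau~\cite{La} found that $E$ decays for the linearized equation. On the torus, the nonlinear problem was solved in~\cite{MV}; see also~\cite{BMM16,GNR}. In $\R^3$ it was solved for screened interactions in~\cite{BMM18,HNR1}. For the Coulomb interaction, the Penrose condition degenerates at zero frequency and the field contains weakly damped plasma oscillations~\cite{BMM22,HNR2,IPWW23}. Nonlinear damping was then obtained by Ionescu, Pausader, Wang and Widmayer~\cite{IPWW24} near the Poisson equilibrium $\mu_P(v)=\pi^{-2}(1+|v|^2)^{-2}$. Another proof is given in~\cite{NWZ}, and the two-dimensional analogue in~\cite{IN}.

For the Hartree equation with short-range interactions, the asymptotic stability of homogeneous states at fixed $\hbar$ is studied in~\cite{LS14,BHS,Yo}, among other works. For integrable interaction kernels, Smith proved damping estimates which are uniform in $\hbar$~\cite{Sm1}, and a semiclassical limit which is uniform in time, with the rate $|\ln\hbar|^{-1/3}$~\cite{Sm2}. The semiclassical limit at positive density had first been studied, for smooth interactions, by Lewin and Sabin~\cite{LS20}. For the Coulomb interaction, the linearized Hartree equation was analyzed by Nguyen and You~\cite{NY}. Bian, Grenier, Lafleche and Nguyen~\cite{BGLN} then obtained linear decay estimates uniformly in $\hbar$, and compared the linearized quantum and classical densities for all times. They also pointed out that, for solutions of infinite mass, the derivation of the nonlinear equation~\eqref{eq:VP} from the Hartree equation was open.

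We prove here the nonlinear versions of these two results of~\cite{BGLN}, for the exact Coulomb interaction and for equilibria with a power-law tail. The class contains $\mu_P$, and also equilibria of finite temperature. To our knowledge, this is the first nonlinear damping result for this interaction which is uniform in $\hbar$, and the first global-in-time derivation of~\eqref{eq:VP} from the Hartree equation near a homogeneous gas in $\R^3$. The thin-tail equilibria of the main theorems of~\cite{BGLN}, such as the Maxwellian, are not covered: their plasma oscillations are too weakly damped for our argument.

\subsection{The Hartree equation in phase space}

Let $h=2\pi\hbar$. The Hartree equation for a self-adjoint operator $\boldsymbol\gamma(t)$ on $L^2(\R^3)$, in a background of unit density, is
\begin{equation}\label{eq:Hartree}
i\hbar\,\partial_t\boldsymbol\gamma=\Bigl[-\tfrac{\hbar^2}{2}\Delta+V,\boldsymbol\gamma\Bigr],\qquad -\Delta V=h^3\boldsymbol\gamma(x,x)-1 .
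\end{equation}
The Wigner transform
\[
f^{\mathrm W}_{\boldsymbol\gamma}(x,v)=\int_{\R^3}e^{-iy\cdot v/\hbar}\,\boldsymbol\gamma(x+\tfrac y2,x-\tfrac y2)\dd y
\]
sends the equilibrium $\mu(-i\hbar\nabla)$ to $\mu(v)$, and $\|f^{\mathrm W}_{\boldsymbol\gamma}\|_{L^2}^2=h^3\tr|\boldsymbol\gamma|^2$. If we write $f^{\mathrm W}_{\boldsymbol\gamma}=\mu+f$, then~\eqref{eq:Hartree} becomes (see~\cite{LP})
\begin{equation}\label{eq:Wigner}
\partial_tf+v\cdot\nabla_xf+\Theta_\hbar[E](\mu+f)=0,
\end{equation}
with $E$ given by~\eqref{eq:field}. Here, with the convention $\widehat B(k)=\int e^{-ik\cdot x}B(x)\dd x$,
\begin{equation}\label{eq:Theta}
\Theta_\hbar[B]u\,(x,v)=\frac1{(2\pi)^3}\int_{-1/2}^{1/2}\int_{\R^3}e^{ik\cdot x}\,\widehat B(k)\cdot\nabla_vu(x,v+y\hbar k)\dd k\dd y .
\end{equation}
For $\hbar=0$, Equation~\eqref{eq:Wigner} is Equation~\eqref{eq:VP}. After a Fourier transform in $v$, with dual variable $\eta$, the operator $\Theta_\hbar[B]$ is the multiplication by $i\chi_B$, where $\chi_B=\int_{-1/2}^{1/2}\eta\cdot B(x+y\hbar\eta)\dd y$. In particular these operators commute with each other, and they are skew-adjoint for real $B$. If $B=-\nabla U$, then
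\begin{equation}\label{eq:chi}
\chi_B=\frac{U(x-\frac{\hbar\eta}2)-U(x+\frac{\hbar\eta}2)}{\hbar},\qquad
\nabla_\eta\chi_B=\frac{B(x+\frac{\hbar\eta}2)+B(x-\frac{\hbar\eta}2)}2 .
\end{equation}

\section{Statement of the main results}

Let $\wt v=\sqrt{1+|v|^2}$ and $\beta\in[1,5/2)$. We assume that $\mu$ is radial, has integral $1$, and extends holomorphically to $\{v\in\CC^3:|\im v|<c_\mu\wt{\re v}\}$ for some $c_\mu>0$. We also assume that
\begin{equation}\label{eq:mu}
|\mu(v)|\le c_\mu^{-1}\wt{\re v}^{-3-\beta}\ \text{ on this set},\qquad \mu(v)\ge c_\mu\wt v^{-3-\beta}\ \text{ on }\R^3 .
\end{equation}
The basic examples are the kappa distributions $\mu_\beta=c_\beta\wt v^{-3-\beta}$, with $\mu_1=\mu_P$. One can also take a Maxwellian, or a Fermi--Dirac distribution at positive temperature, mixed with an arbitrarily small positive amount of $\mu_\beta$. The temperature is finite when $\beta>2$.

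We define
\[
m=0\ \text{ if }1\le\beta<\tfrac32,\qquad m=1\ \text{ if }\tfrac32\le\beta<2,\qquad m=2\ \text{ if }2\le\beta<\tfrac52 .
\]
We fix $\sigma_0>0$ and measure the initial data by
\[
\|f\|_{\init}=\max_{|\alpha|\le5}\ \sup_{k,\eta}\ e^{\sigma_0(|k|+|\eta|)}\,|\partial^\alpha_{k,\eta}\widehat f(k,\eta)| .
\]
We call $f^\init$ \emph{admissible} if it is real-valued, if this norm is finite, and if $\partial^\alpha_{k,\eta}\widehat{f^\init}(0,0)=0$ for $|\alpha|<m$. The last condition is void for $m=0$. For $m=1$ it says that the total charge of the perturbation vanishes. For $m=2$, its dipole moment and its total current vanish as well.

To shorten the formulas, the initial time is $t=1$. A \emph{smooth solution} of~\eqref{eq:Wigner} is a real-valued solution such that $E$ and all the functions $\wt v^3\partial^\alpha_{x,v}f$ are continuous in time with values in $L^2$. The constants $c>0$, and those implicit in $\lesssim$, depend only on $\mu$ and $\sigma_0$.

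\begin{thm}\label{thm:damping}
There exists $\eps_0>0$, depending only on $\mu$ and $\sigma_0$, with the following property. Let $\hbar\in[0,1]$, and let $f^\init_\hbar$ be admissible with $\|f^\init_\hbar\|_{\init}\le\eps\le\eps_0$. Then Equation~\eqref{eq:Wigner} has a unique global smooth solution $f_\hbar$ with $f_\hbar(1)=f_\hbar^\init$. Uniformly in $\hbar$ and $t\ge1$,
\begin{equation}\label{eq:main_rho}
|\hr_\hbar(t,k)|\lesssim\eps\,|k|^m e^{-c|k|t^{1/\beta}},
\end{equation}
and therefore
\begin{equation}\label{eq:main_E}
\|E_\hbar(t)\|_{L^\infty}\lesssim\eps\,t^{-(2+m)/\beta},\qquad\|\rho_\hbar(t)\|_{L^\infty}\lesssim\eps\,t^{-(3+m)/\beta}.
\end{equation}
Moreover, there exists $f^\infty_\hbar\in L^2(\R^6)$ such that
\begin{equation}\label{eq:main_scat}
\|f_\hbar(t,x+tv,v)-f^\infty_\hbar(x,v)\|_{L^2}\lesssim\eps\,t^{-c}.
\end{equation}
\end{thm}

For $\hbar>0$, Inequality~\eqref{eq:main_scat} says that $\boldsymbol\gamma(t)-\mu(-i\hbar\nabla)$ approaches a free Schr\"odinger evolution in the semiclassical Hilbert--Schmidt norm. For $\mu=\mu_P$ the field decays like $t^{-2}$, as in the linearized equation. We next compare the quantum and classical solutions.

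\begin{thm}\label{thm:limit}
Let $f_\hbar$ and $f_0$ be solutions given by Theorem~\ref{thm:damping}, and let
\[
\Delta_\hbar=\eps\hbar^2+\|f_\hbar^\init-f_0^\init\|_{\init}.
\]
Set $p=0$ if $\beta<2$ and $p=2/5$ if $\beta\ge2$. Then, for all $t\ge1$,
\begin{equation}\label{eq:limit_rho}
|\hr_\hbar(t,k)-\hr_0(t,k)|\lesssim\Delta_\hbar\,t^p\,|k|^me^{-c|k|t^{1/\beta}},
\end{equation}
and in particular
\begin{equation}\label{eq:limit_E}
\|E_\hbar(t)-E_0(t)\|_{L^\infty}+\|\rho_\hbar(t)-\rho_0(t)\|_{L^\infty}\lesssim\Delta_\hbar\,t^{-6/5}.
\end{equation}
The Wigner transforms and the scattering states satisfy
\begin{equation}\label{eq:limit_f}
\|f_\hbar(t)-f_0(t)\|_{L^2}\lesssim\min(\Delta_\hbar t^2,\Delta_\hbar^{c}),\qquad\|f^\infty_\hbar-f^\infty_0\|_{L^2}\lesssim\Delta_\hbar^{c}.
\end{equation}
\end{thm}

Let us describe the main difficulty. Along the free flow the nonlinearity has size $t|E|$, and the bound~\eqref{eq:main_E} does not make this integrable. The classical proofs~\cite{IPWW24,NWZ,IN} integrate by parts along the characteristics, which Equation~\eqref{eq:Wigner} does not have. At fixed $\hbar$ one can bound $\Theta_\hbar[E]$ by $2\|V\|_{L^\infty}/\hbar$, but this is not uniform.

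Our main tool is the weight~\eqref{eq:theta}, which depends on the time $t$ at which the density is observed. It has a positive radius of analyticity in the velocity frequency $\xi$, and a \emph{negative} radius in the distance $|\xi-tk|$ to the frequencies which are visible at time $t$. It replaces the integrability of $t|E|$ by, in effect, that of $t|\nabla E|$. The resulting estimate uses only absolute values, so it does not see $\hbar$.

Several other ingredients are borrowed. Analytic norms with a decreasing radius or a shifted time are used in~\cite{MV,BMM16,GNR}. The Fourier formulation is that of~\cite{BMM18,Sm1}. The splitting of the field into an oscillatory part and a smaller remainder comes from~\cite{IPWW24}, and the use of the divergence structure of $\rho E$ from~\cite{NWZ,IN}.

\section{The Wigner equation in Fourier variables}

Throughout the paper $r=|k|$. Let $S_\hbar(y)=\frac2\hbar\sin(\frac{\hbar y}2)$ and $S_0(y)=y$. For a function $g(s,k,\xi)$, and with the notation $\eta=\xi-sk$, we set
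\begin{align*}
L_\hbar[\rho]\mu\,(s,k,\xi)&=-\frac{\hr(s,k)}{r^2}\,S_\hbar(k\cdot\eta)\,\widehat\mu(\eta),\\
N_\hbar[\rho]g\,(s,k,\xi)&=-\frac1{(2\pi)^3}\int_{\R^3}\frac{\hr(s,l)}{|l|^2}\,S_\hbar(l\cdot\eta)\,g(s,k-l,\xi-sl)\dd l .
\end{align*}
We also define
\[
\cI X(s,k,\xi)=\int_1^sX(\tau,k,\xi)\dd\tau,\qquad\cT X(t,k)=\int_1^tX(s,k,tk)\dd s .
\]
By~\eqref{eq:chi}, Equation~\eqref{eq:Wigner} for the profile $g(s,k,\xi)=\widehat f(s,k,\xi-sk)$ reads
\begin{equation}\label{eq:profile}
g=g^\init+\cI L_\hbar[\rho]\mu+\cI N_\hbar[\rho]g,\qquad g^\init(k,\xi)=\widehat{f^\init}(k,\xi-k),
\end{equation}
together with $\hr(t,k)=g(t,k,tk)$. Taking $\xi=tk$ gives the Volterra equation
\begin{equation}\label{eq:Volterra}
\hr(t,k)+\int_1^tK_\hbar(t-s,k)\,\hr(s,k)\dd s=H(t,k),
\end{equation}
with
\[
K_\hbar(t,k)=\frac{S_\hbar(tr^2)}{r^2}\,\widehat\mu(tk),\qquad H=H^\circ+\cT N_\hbar[\rho]g,\qquad H^\circ(t,k)=\widehat{f^\init}(k,(t-1)k).
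\]
For an arbitrary right-hand side $H$, we denote the solution of~\eqref{eq:Volterra} by $\cR_\hbar H$.

\section{Study of the dielectric function}

This section and the next adapt the linear theory of~\cite{BMM22,HNR2,IPWW23,NY,BGLN} to our equilibria.

\subsection{Reduction to an averaged equilibrium}

Let $F(u)=\int_{\R^2}\mu(u,v')\dd v'$ and, for $q\ge0$, let $F_q(u)=\int_{-1/2}^{1/2}F(u+yq)\dd y$. The function $F$ is even and $F'(u)=-2\pi u\,\mu(u,0,0)$. Hence $F_q$ is even, has integral $1$, and $F_q'(u)<0$ for $u>0$. For $q\le1$, it is holomorphic and $O(\wt u^{-1-\beta})$ in a fixed conic neighborhood of $\R$, and
\begin{equation}\label{eq:tail}
-F_q'(u)\gtrsim u^{-2-\beta}\qquad\text{for }u\ge1 .
\end{equation}
With $q=\hbar r$ we have $K_\hbar(t,k)=t\,\widehat{F_q}(tr)$. Thus, for $\re z>0$, the dielectric function is
\[
D_\hbar(z,k)=1+\int_0^\infty e^{-zt}K_\hbar(t,k)\dd t=1-\frac{Z_q(w)}{r^2},\qquad w=\frac{iz}r,
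\]
where
\[
Z_q(w)=\int_\R\frac{F_q(u)}{(u-w)^2}\dd u=\int_\R\frac{F_q'(u)}{u-w}\dd u=\int_{-1/2}^{1/2}Z_0(w+yq)\dd y .
\]

\begin{lem}\label{lem:Z}
There exists $\sigma_1\in(0,1/2]$ such that, for $q\le1$, $Z_q$ extends holomorphically to $\Omega=\{\im w>-\sigma_1(1+|\re w|)\}$, where
\begin{equation}\label{eq:Z}
|Z_q|\lesssim\wt w^{-2},\qquad|w^2Z_q-1|\lesssim|w|^{-1/2},\qquad|Z_q-Z_0|\lesssim q^2\wt w^{-4}.
\end{equation}
For all $q\ge0$, on every horizontal line in $\{\im w>-\sigma_1\}$,
\begin{equation}\label{eq:Zline}
\|Z_q\|_{L^1\cap L^\infty}\lesssim1,\qquad\|Z_q-Z_0\|_{L^1}\lesssim q^2 .
\end{equation}
Finally, $\im Z_q=\pi F_q'$ on $\R$, and $Z_q(w)\notin[0,\infty)$ whenever $\im w\ge0$.
\end{lem}

\begin{proof}
Move the $u$ integral to the curve $\im u=-4\sigma_1(1+|\re u|)$, with $\sigma_1$ small. On this curve $|u-w|\gtrsim\wt u+|w|$ for $w\in\Omega+[-\frac12,\frac12]$. This gives $|Z_q|\lesssim\wt w^{-2}$ and $|Z_0''|\lesssim\wt w^{-4}$. It also gives
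\[
\Bigl|\frac{w^2}{(u-w)^2}-1\Bigr|\lesssim\frac{|u|}{|u|+|w|}\le\frac{|u|^{1/2}}{|w|^{1/2}},
\]
which proves the second bound in~\eqref{eq:Z}. The third bound and~\eqref{eq:Zline} follow from the expression of $Z_q$ as a centered average of $Z_0$.

The formula for $\im Z_q$ is the Plemelj formula. It shows that $Z_q(w)$ is not real for real $w\ne0$. If $\im w>0$ or $w=0$, then
\[
Z_q(w)=\int_0^\infty\frac{2uF_q'(u)}{u^2-w^2}\dd u .
\]
Since $F_q'<0$, this number is not real unless $w\in i\R$, and in that case it is negative.
\end{proof}

\subsection{Location of the zeros}

\begin{lem}\label{lem:zeros}
There exist $r_0\in(0,1]$ and $\sigma_2\in(0,\sigma_1)$ such that the following holds for all $\hbar\in[0,1]$. If $r\le r_0$, then $D_\hbar$ has exactly two zeros $z_\pm$ to the right of the curve $\Sigma=\{\re z=-\sigma_2(r+|\im z|)\}$. They satisfy $z_-=\overline{z_+}$ and
\[
|z_\pm\mp i|\le\tfrac18,\qquad\re z_\pm\le-c\,r^\beta,\qquad|\partial_zD_\hbar(z_\pm,k)|\gtrsim1 .
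\]
Moreover $|z^2D_\hbar|\gtrsim\wt z^2$ on $\Sigma$. If $r\ge r_0$, then $|D_\hbar|\gtrsim1$ for $\re z\ge-cr$.
\end{lem}

\begin{proof}
Let $r\le1$. For $w\in\Omega$, Lemma~\ref{lem:Z} gives
\begin{equation}\label{eq:P}
\varphi(z):=z^2D_\hbar(z,k)=z^2+w^2Z_q(w)=z^2+1+O(|w|^{-1/2}).
\end{equation}
The discs $|z\mp i|\le\sigma_1/4$ lie in this region. Fix $w_0$ so large that $|\varphi|\gtrsim\wt z^2$ outside the discs when $|w|\ge w_0$. By Lemma~\ref{lem:Z} and compactness, we can then choose $\sigma_2$ such that $Z_q(w)$ stays at a positive distance from $[0,\infty)$ for $q\le1$, $|w|\le w_0$ and $\im w\ge-\sigma_2(1+w_0)$. For such $w$ we have $|D_\hbar|\gtrsim r^{-2}$, and hence $|\varphi|\gtrsim1$ if in addition $z\in\Sigma$.

In the discs, $\varphi=z^2+1+O(r^{1/2})$. If $r_0$ is small, Rouch\'e's theorem gives one zero $z_\pm=\pm i+O(r^{1/2})$ in each disc. These zeros lie to the right of $\Sigma$, and $|\varphi|\gtrsim1$ on the part of $\Sigma$ inside the discs. By Cauchy's estimate, $\varphi'=2z+O(r^{1/2})$ near $\pm i$. Writing $z_+=x+iy$, we get
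\[
0=\varphi(iy)+x\bigl(2i+O(r^{1/2})\bigr),\qquad\im\varphi(iy)=\pi(y/r)^2\,|F_q'(y/r)|\gtrsim r^\beta
\]
by~\eqref{eq:tail}. Taking imaginary parts gives $x\le-cr^\beta$.

By~\eqref{eq:Zline}, there is $r_1$ such that $|D_\hbar|\ge1/2$ for $r\ge r_1$ and $\im w>-\sigma_1$. For $r_0\le r\le r_1$, $D_\hbar$ tends to $1$ uniformly as $|w|\to\infty$ and does not vanish for $\im w\ge0$. Compactness gives the last claim.
\end{proof}

\section{Study of the Green functions}

At low frequencies it is convenient to factor $(z+r)^2$ out of $1/D_\hbar$.

\begin{lem}\label{lem:Green}
The following holds uniformly in $\hbar\in[0,1]$.
\begin{enumerate}
\item If $r\le r_0$, then $(z+r)^{-2}D_\hbar^{-1}$ is the Laplace transform of
\[
G(t,k)=a_+e^{z_+t}+a_-e^{z_-t}+\Gr(t,k),
\]
where $a_-=\overline{a_+}=O(1)$ and $|\Gr|+|\partial_t\Gr|\lesssim r^{1/2}\wt t^{-1/2}e^{-crt}$.
\item If $r>r_0$, then $D_\hbar^{-1}-1$ is the Laplace transform of a function which is $O(e^{-crt})$.
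\item For all $r$, $D_0/D_\hbar-1$ is the Laplace transform of a function which is
\[
O\bigl(\hbar^2re^{-crt}+\hbar^2\mathbf 1_{r\le r_0}\,r^4e^{-cr^\beta t}\bigr).
\]
\end{enumerate}
\end{lem}

\begin{proof}
For fixed $k$ the three functions are $O(|z|^{-2})$ at infinity. We can therefore move the inversion contour to $\Sigma$ if $r\le r_0$, and to $\re z=-cr$ otherwise. The terms $a_\pm e^{z_\pm t}$ are the residues. On $\Sigma$ we have $|z+r|\gtrsim|z|\gtrsim r$, so~\eqref{eq:P} and Lemma~\ref{lem:zeros} give
\[
\Bigl|\frac1{(z+r)^2D_\hbar}-\frac1{z^2+1}\Bigr|\lesssim\Bigl(\frac r{|z|}\Bigr)^{1/2}\wt z^{-2}.
\]
As in~\cite{BMM22,BGLN}, we may subtract the rational function, because its poles lie to the right of $\Sigma$ and thus $\int_\Sigma e^{zt}(z^2+1)^{-1}\dd z=0$. Consequently
\[
|\Gr|+|\partial_t\Gr|\lesssim r^{1/2}e^{-\sigma_2rt}\int_0^\infty e^{-\sigma_2yt}\,y^{-1/2}\wt y^{-1}\dd y,
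\]
which proves (1). Statement (2) follows from $D_\hbar^{-1}-1=r^{-2}Z_q/D_\hbar$ and~\eqref{eq:Zline}. Finally, $D_0/D_\hbar-1=r^{-2}(Z_q-Z_0)/D_\hbar$, and $1/D_\hbar$ is bounded on the contour. By~\eqref{eq:Z} and~\eqref{eq:Zline}, the contour integral is $O(\hbar^2re^{-crt})$ and the residues at $z_\pm$ are $O(\hbar^2r^4)$.
\end{proof}

For $r\le r_0$, taking Laplace transforms in~\eqref{eq:Volterra} yields
\begin{multline}\label{eq:resolvent}
\cR_\hbar H(t)=\partial_tG(t-1)\,H(1)+G(t-1)\bigl(\partial_tH(1)+2rH(1)\bigr)\\
+\int_1^tG(t-\tau)\,(\partial_\tau+r)^2H(\tau)\dd\tau .
\end{multline}

\section{Study of the nonlinear terms}

\subsection{Weights and norms}

Since $\frac{2+m}2\le\beta<\frac{3+m}2$, we can fix an exponent $\kappa$ with $\frac2{3+m}<\kappa<\frac1\beta$. Then
\begin{equation}\label{eq:exponents}
\kappa<1,\qquad\delta:=(3+m)\kappa-2\in(0,1),\qquad(m+1)\kappa<\tfrac32 .
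\end{equation}
Let $b_0>0$ be small compared with $\sigma_0$ and with the constants $c$ in Lemma~\ref{lem:Green} and in~\eqref{eq:muR} below. Given $0<b'\le b\le b_0$, we set
\[
\lambda(t)=b\,(t^{1/\beta}+t^\kappa),\qquad\Phi(t,k)=(1+t^\kappa r)^{10}e^{\lambda(t)r}.
\]
For $1\le s\le t$ we define
\begin{equation}\label{eq:theta}
\theta_t(s,k,\xi)=a(s)\,|\xi|-d(s)\,|\xi-tk|,
\end{equation}
where
\[
a(s)=\frac{\lambda(t)}t+\frac b2\,(s^{\kappa-1}-t^{\kappa-1}),\qquad d(s)=\frac{b'(1-\kappa)}4\,\frac{s^\kappa}t .
\]
Note that $\frac b2s^{\kappa-1}\le a(s)\le3b$. For $2\le j\le5$ we also set
\[
P_j(\xi)=\frac{(1+t^{\kappa-1}|\xi|)^9}{(1+|\xi|/t)^j},\qquad W_j=r^{2-m}P_j(\xi)\,e^{\theta_t(s,k,\xi)} .
\]
Given $T\in[1,\infty]$, the norms for densities, profiles and sources are
\begin{gather*}
\|\rho\|=\sup\,r^{-m}\Phi(t,k)\,|\hr(t,k)|,\\
\|g\|_j=\sup\,W_j\,|\partial_\xi^\alpha g(s,k,\xi)|,\qquad[X]_j=\sup\,\frac{s^{2-\kappa}}{\wt\eta}\,W_j\,|\partial_\xi^\alpha X(s,k,\xi)| .
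\end{gather*}
The suprema are over $1\le s\le t\le T$, $k\neq0$, $\xi\in\R^3$ and $|\alpha|\le j$. We write $\|\hr\|$ and $\|\rho\|$ indifferently. The velocity tail is measured by the norms
\[
\|g\|_\cB=\inf\ \sup_R\ \max_{2\le j\le5}R^{\beta+2-j}\|g_R\|_j,\qquad[X]_\cB=\inf\ \sup_R\ \max_{2\le j\le5}R^{\beta+2-j}[X_R]_j .
\]
Here $R$ ranges over $1,2,4,\dots$, and the infima are over the decompositions $g=\sum_Rg_R$ and $X=\sum_RX_R$. These norms control $\|g\|_2$ and $[X]_2$.

We use two choices of parameters. With $\vartheta=\delta/12$, they are
\[
(b,b')=(b_0,\vartheta b_0/2)\qquad\text{and}\qquad(b,b')=(\vartheta b_0,\vartheta b_0).
\]
Objects built from the second choice carry a star. The lemmas and propositions of this section hold for both choices, uniformly in $T$ and $\hbar$. Since
\begin{equation}\label{eq:eta}
\eta=\xi-sk=\bigl(1-\tfrac st\bigr)\xi+\tfrac st\,(\xi-tk),
\end{equation}
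the two choices are related by
\begin{equation}\label{eq:gap}
\theta_t-\theta_t^*\ge c\,s^{\kappa-1}|\eta|,\qquad\Phi(s,k)\ge e^{cs^\kappa r}\,\Phi^*(s,k).
\end{equation}

\begin{lem}\label{lem:weights}
Let $1\le s\le t$ and $l\in\R^3$. Then
\begin{gather}
-\partial_s\theta_t(s,k,\xi)\gtrsim s^{\kappa-2}|\eta|,\label{eq:W1}\\
\theta_t(s,k,\xi)\le\theta_t(s,k-l,\xi-sl)+\bigl(\lambda(s)-cs^\kappa(1-\tfrac st)\bigr)|l| .\label{eq:W2}
\end{gather}
Moreover, with $\omega(l)=(1+s^\kappa|l|)^{-4}+(1+s^\kappa|l-\xi/s|)^{-4}$,
\begin{equation}\label{eq:W3}
\frac{\wt l^jP_j(\xi)\,e^{\theta_t(s,k,\xi)}}{\Phi(s,l)}\lesssim\frac{\omega(l)}{1+s^\kappa|l|}\,P_j(\xi-sl)\,e^{\theta_t(s,k-l,\xi-sl)} .
\end{equation}
\end{lem}

\begin{proof}
We have $-\partial_s\theta_t\gtrsim s^{\kappa-2}(|\xi|+\frac st|\xi-tk|)$, so~\eqref{eq:W1} follows from~\eqref{eq:eta}. The shift $(k,\xi)\to(k-l,\xi-sl)$ changes $\theta_t$ by at most $(sa(s)+(t-s)d(s))|l|$. Using $\beta\ge1$, and $1-y^{1-\kappa}\ge(1-\kappa)(1-y)$ for $y\in[0,1]$, we find
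\[
\lambda(s)-sa(s)\ge\tfrac b2\,(s^\kappa-st^{\kappa-1})\ge\tfrac b2\,(1-\kappa)\,s^\kappa(1-\tfrac st).
\]
The quantity $(t-s)d(s)$ is at most half of the right-hand side. This proves~\eqref{eq:W2}.

The function $P_j$ is nondecreasing in $|\xi|$, and
\[
P_j(2\xi)\lesssim P_j(\xi),\qquad P_j(\xi)\ge(1+t^{\kappa-1}|\xi|)^4,\qquad P_j(sl)\le(1+s^\kappa|l|)^9 .
\]
If $|\xi-sl|\ge s|l|$, then $P_j(\xi)\lesssim P_j(\xi-sl)$, and~\eqref{eq:W3} follows from~\eqref{eq:W2} and $\wt l^j\le(1+s^\kappa|l|)^5$. Otherwise $P_j(\xi)\lesssim P_j(sl)$. If $s\le t/2$, the factor $e^{-cs^\kappa|l|/2}$ from~\eqref{eq:W2} absorbs all the powers of $1+s^\kappa|l|$. If $s\ge t/2$, we use instead
\[
\wt l^jP_j(sl)\lesssim(1+s^\kappa|l|)^9,\qquad P_j(\xi-sl)\gtrsim(1+s^\kappa|l-\xi/s|)^4 .\qedhere
\]
\end{proof}

\subsection{Transport by a given field}

\begin{lem}\label{lem:N}
For $2\le j\le5$,
\begin{equation}\label{eq:N}
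[N_\hbar[\rho]g]_j\lesssim\|\rho\|\,\|g\|_j,\qquad\|\cI X\|_j\lesssim[X]_j .
\end{equation}
Moreover, for $|\alpha|\le j$,
\begin{equation}\label{eq:trace}
|\cT\partial_\xi^\alpha X(t,k)|\lesssim[X]_j\,\frac{r^{m-2}\wt k^j}{\Phi(t,k)} .
\end{equation}
\end{lem}

\begin{proof}
Uniformly in $\hbar\in[0,1]$, for $|\alpha|\le j$,
\begin{equation}\label{eq:S}
|\partial_\xi^\alpha S_\hbar(l\cdot\eta)|\le|l|\wt l^j\wt\eta .
\end{equation}
Using~\eqref{eq:W3}, and then $r^{2-m}\lesssim|l|^{2-m}+|k-l|^{2-m}$, we obtain
\begin{align*}
W_j\,|\partial_\xi^\alpha N_\hbar[\rho]g|&\lesssim\|\rho\|\|g\|_j\wt\eta\int r^{2-m}|l|^{m-1}|k-l|^{m-2}\frac{\omega(l)}{1+s^\kappa|l|}\dd l\\
&\lesssim\|\rho\|\|g\|_j\wt\eta\,s^{-\kappa}\int\bigl(|l|^{m-2}+|k-l|^{m-2}\bigr)\,\omega(l)\dd l .
\end{align*}
The last integral is $O(s^{-\kappa(1+m)})$, and $s^{-\kappa(2+m)}=s^{\kappa-2-\delta}$. This proves the first bound. The second follows from~\eqref{eq:W1} and $\kappa<1$, which give
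\[
\int_1^s\tau^{\kappa-2}\bigl(1+|\xi-\tau k|\bigr)\,e^{\theta_t(s,k,\xi)-\theta_t(\tau,k,\xi)}\dd\tau\lesssim1 .
\]
For~\eqref{eq:trace}, put $x=tr(s^{\kappa-1}-t^{\kappa-1})$, so that $\theta_t(s,k,tk)=\lambda(t)r+bx/2$. In view of the value of $P_j(tk)$, it suffices to show that
\[
\int_1^ts^{\kappa-2}\bigl(1+r(t-s)\bigr)e^{-bx/2}\dd s\lesssim\frac1{1+t^\kappa r}.
\]
We have $|\mathrm dx|=(1-\kappa)trs^{\kappa-2}\dd s$. The term $1$ therefore contributes $O(\min(1,(tr)^{-1}))$, and the other term contributes a multiple of $\int(1-s/t)e^{-bx/2}\dd x$. By convexity, $x\ge(1-\kappa)t^\kappa r(1-s/t)$. Hence $1-s/t\lesssim(1+x)/(1+t^\kappa r)$, and the claim follows.
\end{proof}

\begin{lem}\label{lem:L}
There is a decomposition $\mu=\sum_R\mu_R$ such that, for $2\le j\le5$ and $|\alpha|\le j$,
\begin{equation}\label{eq:L}
W_j\,|\partial_\xi^\alpha L_\hbar[\rho]\mu_R|\lesssim r^{1-m}\Phi(s,k)|\hr(s,k)|\ R^{j-1-\beta}\wt{R\eta}^{-2}e^{-c|\eta|}.
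\end{equation}
Consequently $\|\cI L_\hbar[\rho]\mu_R\|_j\lesssim R^{j-2-\beta}\|\rho\|$.
\end{lem}

\begin{proof}
Let $\zeta(v)=\exp(-(v\cdot v)^5)$. We multiply $\mu$ by $\zeta(v)$ for $R=1$, and by $\zeta(v/R)-\zeta(2v/R)$ for $R\ge2$, and call the result $\mu_R$. In a sufficiently thin conic neighborhood of $\R^3$,
\[
|\mu_R(v)|\lesssim\wt v^{-3-\beta}\,(\wt v/R)^{10}\,\wt{v/R}^{-20}.
\]
Cauchy's estimates give $|\partial^\gamma\mu_R(v+iy)|\lesssim R^{-3-\beta-|\gamma|}\wt{v/R}^{-10}$ for $|\gamma|\le3$, real $v$ and $|y|\le c$. Thus $(1-R^2\Delta)(v^\alpha\nabla\mu_R)$ has $L^1$ norm $O(R^{j-1-\beta})$ on each of the sets $\R^3+iy$. Shifting the contour in its Fourier transform, we get
\begin{equation}\label{eq:muR}
|\partial^\alpha(\eta\,\widehat{\mu_R}(\eta))|\lesssim R^{j-1-\beta}\wt{R\eta}^{-2}e^{-c|\eta|}.
\end{equation}
Now write $S_\hbar(k\cdot\eta)=\sinc(\hbar k\cdot\eta/2)\,k\cdot\eta$, where $\sinc y=\sin(y)/y$. The derivatives of the first factor, up to order $j$, are $O(\wt k^j)$. Inequality~\eqref{eq:W3} with $l=k$ gives
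\[
\wt k^jP_j(\xi)\,e^{\theta_t(s,k,\xi)}\lesssim\Phi(s,k)\wt\eta^9e^{3b|\eta|},
\]
and~\eqref{eq:L} follows since $b_0$ is small. For the last claim, we use that $\theta_t$ decreases in $s$ and that $\int r\wt{R(\xi-sk)}^{-2}\dd s\lesssim R^{-1}$.
\end{proof}

\begin{prop}\label{prop:transport}
If $\|\rho\|$ is smaller than a constant independent of $\hbar$ and $T$, then $(1-\cI N_\hbar[\rho])^{-1}=\sum_n(\cI N_\hbar[\rho])^n$ is uniformly bounded for the norms $\|\cdot\|_j$ and $\|\cdot\|_\cB$. The solution of~\eqref{eq:profile} given by this series is $g=\sum_Rg_R$, where
\begin{equation}\label{eq:gR}
g_R=(1-\cI N_\hbar[\rho])^{-1}\bigl(\mathbf 1_{R=1}\,g^\init+\cI L_\hbar[\rho]\mu_R\bigr),
\end{equation}
and $\|g_R\|_j\lesssim R^{j-2-\beta}(\|f^\init\|_{\init}+\|\rho\|)$.
\end{prop}

\begin{proof}
Since $\theta_t\le3b|\xi|$ and $b_0$ is small, $\|g^\init\|_j\lesssim\|f^\init\|_{\init}$. The rest follows from~\eqref{eq:N} and Lemma~\ref{lem:L}.
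\end{proof}

\subsection{The density generated by a source}

Let $\partial_e=r^{-1}k\cdot\nabla_\xi$ and $X=N_\hbar[\rho]g$. Since $S_\hbar(0)=0$ and $S_\hbar'(0)=1$, the function $\cT X$ vanishes with its time derivative at $t=1$, and
\[
(\partial_t+r)^2\cT X=r^2\,\cT(1+\partial_e)^2X+Q[\rho,\rho_g].
\]
Here $\hr_g(t,k)=g(t,k,tk)$ and
\[
Q[\rho_1,\rho_2](t,k)=-\frac1{(2\pi)^3}\int\frac{k\cdot l}{|l|^2}\,\hr_1(t,l)\,\hr_2(t,k-l)\dd l .
\]
We separate the two terms. For any $U(t,k)$ and any source $X$, let
\begin{gather*}
\cJ U(t,k)=\mathbf 1_{r\le r_0}\int_1^t(t-\tau)\,e^{-r(t-\tau)}U(\tau,k)\dd\tau,\\
\widetilde\cT X=\mathbf 1_{r>r_0}\cT X+\cJ\bigl(r^2\cT(1+\partial_e)^2X\bigr).
\end{gather*}
Since $\cJ$ inverts $(\partial_t+r)^2$ for $r\le r_0$, we have
\begin{equation}\label{eq:split}
\cT N_\hbar[\rho]g=\widetilde\cT N_\hbar[\rho]g+\cJ Q[\rho,\rho_g].
\end{equation}

\begin{prop}\label{prop:response}
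If $f^\init$ is admissible, then
\begin{gather*}
\|\cR_\hbar H^\circ\|\lesssim\|f^\init\|_{\init},\qquad\|\cR_\hbar\widetilde\cT X\|\lesssim[X]_\cB,\\
\|\cR_\hbar\cJ(Q[\rho_1,\rho_2]+Q[\rho_2,\rho_1])\|\lesssim\|\rho_1\|\,\|\rho_2\| .
\end{gather*}
\end{prop}

\begin{proof}
For $1\le\tau\le t$ we have $t^\kappa-\tau^\kappa\le t^{1/\beta}-\tau^{1/\beta}\le\min(t-\tau,(t-\tau)^{1/\beta})$. Since $r(t-\tau)^{1/\beta}\le1+r^\beta(t-\tau)$, it follows that
\begin{equation}\label{eq:ratio}
\Phi(t,k)\lesssim\Phi(\tau,k)\,e^{3b\min(r,r^\beta)(t-\tau)} .
\end{equation}
The kernels of Lemma~\ref{lem:Green} absorb this factor. For $r>r_0$, the claims therefore follow from Lemma~\ref{lem:Green}(2), from $|H^\circ|\le\|f^\init\|_{\init}e^{-\sigma_0rt}$, and from~\eqref{eq:trace} with $j=2$. In the rest of the proof $r\le r_0$, and we use Formula~\eqref{eq:resolvent}.

\emph{The source $X$.} Let $X=\sum X_R$ with $[X_R]_j\le R^{j-2-\beta}$. For $0\le n\le3$, set
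\[
U_n=r^2\,\cT\partial_e^n(1+\partial_e)^2X_R,\qquad B_n(t)=r^2\,\partial_e^n(1+\partial_e)^2X_R(t,k,tk).
\]
Then $\partial_tU_n=rU_{n+1}+B_n$ for $n\le2$. By~\eqref{eq:trace} and the definition of $[\,\cdot\,]_j$,
\[
|U_n|\lesssim R^{n-\beta}\,\frac{r^m}\Phi,\qquad|B_n|\lesssim R^{n-\beta}\,\frac{r^m}\Phi\,\bigl(t^{\kappa-2}+rt^{\kappa-1}\bigr).
\]
We have to bound $\sum_R\int_1^tG(t-\tau)U_0(\tau)\dd\tau$. Since $\int_0^\infty|\Gr|e^{3brt}\dd t\lesssim1$, the kernel $\Gr$ contributes $O(r^m/\Phi)$. For $z=z_\pm$, let $I_n=\int_1^te^{z(t-\tau)}U_n(\tau)\dd\tau$. Taking absolute values gives
\begin{equation}\label{eq:In}
|I_n|\lesssim R^{n-\beta}\,r^{-\beta}\,\frac{r^m}\Phi .
\end{equation}
With $n=0$, this is summable over $R\ge1/r$, with sum $O(r^m/\Phi)$. For $R<1/r$ we integrate by parts:
\[
zI_n=-U_n(t)+rI_{n+1}+\int_1^te^{z(t-\tau)}B_n(\tau)\dd\tau .
\]
The last term is $O(R^{n-\beta}r^m/\Phi)$, because $\int_1^tr\tau^{\kappa-1}e^{-cr^\beta(t-\tau)}\dd\tau\lesssim r^{1-\beta\kappa}\le1$. We use this identity for $n=0,1,2$, and then~\eqref{eq:In} for $n=3$. This yields
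\[
|I_0|\lesssim\bigl(R^{-\beta}+(rR)^{3-\beta}\bigr)\frac{r^m}\Phi,
\]
and the sum over $R<1/r$ is again $O(r^m/\Phi)$.

\emph{The initial data.} Let $\|f^\init\|_{\init}=1$. Admissibility gives $|H^\circ(1)|+|\partial_tH^\circ(1)|\lesssim r^m$, which controls the first two terms of~\eqref{eq:resolvent}. The functions $U_n=r^{-n}\partial_t^n(\partial_t+r)^2H^\circ$ satisfy $\partial_tU_n=rU_{n+1}$, and $|U_n|\lesssim r^2e^{-\sigma_0rt}\lesssim r^m/\Phi$ for $n\le3$. The previous argument applies with $R=1$ and $B_n=0$. The additional boundary terms $e^{z(t-1)}U_n(1)$ are $O(r^m/\Phi)$ by~\eqref{eq:ratio}.

\emph{The quadratic term.} With $l'=k-l$, we have the identity
\[
\Bigl|\frac l{|l|^2}+\frac{l'}{|l'|^2}\Bigr|=\frac r{|l||l'|}.
\]
By symmetry we may restrict the integral to $|l'|\ge|l|$, where $r/2\le|l'|\le1+|l|$. We obtain
\begin{equation}\label{eq:Q}
\begin{aligned}
|Q[\rho_1,\rho_2]+Q[\rho_2,\rho_1]|&\lesssim\|\rho_1\|\|\rho_2\|\int_{|l'|\ge|l|}\frac{r^2|l|^{m-1}|l'|^{m-1}}{\Phi(t,l)\Phi(t,l')}\dd l\\
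&\lesssim\|\rho_1\|\|\rho_2\|\,\frac{r^{\min(m+1,2)}}{\Phi(t,k)}\,t^{-\kappa(2+m)} .
\end{aligned}
\end{equation}
Since $\kappa(2+m)>1$ and $|G|\lesssim e^{-cr^\beta t}$, the claim follows from~\eqref{eq:ratio}.
\end{proof}

\section{Proof of the main theorems}

\subsection{Global existence and decay}

We prove here Theorem~\ref{thm:damping}, except for~\eqref{eq:main_scat}. Let $T=\infty$. We work in the Banach space of densities with $\|\rho\|<\infty$ such that $\hr$ is continuous in $t$ and $\hr(t,-k)=\overline{\hr(t,k)}$. For small $\rho$, let $g$ be given by Proposition~\ref{prop:transport}, and set
\[
\cF_\hbar(\rho,f^\init)=\cR_\hbar\bigl(H^\circ+\widetilde\cT N_\hbar[\rho]g+\cJ Q[\rho,\rho]\bigr).
\]
Consider two pairs $(\rho_1,f_1^\init)$ and $(\rho_2,f_2^\init)$ whose norms are at most a small number $\eps_1$. Their profiles satisfy
\[
(1-\cI N_\hbar[\rho_1])(g_1-g_2)=g_1^\init-g_2^\init+\cI L_\hbar[\rho_1-\rho_2]\mu+\cI N_\hbar[\rho_1-\rho_2]g_2 .
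\]
Hence $\|g_1-g_2\|_\cB\lesssim\|f_1^\init-f_2^\init\|_{\init}+\|\rho_1-\rho_2\|$. By~\eqref{eq:N} and Proposition~\ref{prop:response},
\begin{equation}\label{eq:Lipschitz}
\|\cF_\hbar(\rho_1,f_1^\init)-\cF_\hbar(\rho_2,f_2^\init)\|\lesssim\|f_1^\init-f_2^\init\|_{\init}+\eps_1\|\rho_1-\rho_2\| .
\end{equation}
This estimate also holds for the starred norms and for every $T$. Since $\cF_\hbar(0,0)=0$, the contraction principle gives, for $\eps_0$ small independently of $\hbar$, a fixed point $\rho$ with $\|\rho\|+\|g\|_\cB\lesssim\eps$. It satisfies~\eqref{eq:main_rho}, and hence~\eqref{eq:main_E}.

We check that $\rho=\rho_g$. Take $\xi=tk$ in~\eqref{eq:profile}, use~\eqref{eq:split}, and subtract the fixed point equation. This gives $\hr_g-\hr=\cJ Q[\rho,\rho_g-\rho]$. The function $y(t)=\sup_kr^{2-m}|\hr_g-\hr|$ is bounded. As in the proof of Lemma~\ref{lem:N}, $|Q[\rho,\rho_g-\rho]|\lesssim r^{m-1}y$. The kernel of $\cJ$ is at most $1/r$, so $y(t)\lesssim\int_1^ty$, and therefore $y=0$.

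Our norms allow $g$ to grow in $k$, so we must still show that $g$ is the profile of a smooth solution. Let $\widehat E=-ik\hr/r^2$. Then $E$ is continuous in time with values in every Sobolev space. With this $E$ fixed, Equation~\eqref{eq:Wigner} is linear. The operator $\Theta_\hbar[E]$ is skew-adjoint, it commutes with $\nabla_v$, and $[\nabla_x,\Theta_\hbar[E]]=\Theta_\hbar[\nabla E]$. By~\eqref{eq:chi}, its iterated commutators with $v$ are bounded uniformly in $\hbar$. Since $\wt v^3\nabla\mu\in H^n$ for all $n$, the usual energy estimates give a solution $f$ for which all the $\wt v^3\partial^\alpha f$ are continuous with values in $L^2$.

If $\hbar>0$, then $\Theta_\hbar[E]$ is bounded on $L^2$, since $V$ is bounded. The profile of $f$ is then the sum in $L^2$ of its Duhamel series, which is the series defining $g$. If $\hbar=0$, we keep $E$ fixed and let a positive Planck constant tend to $0$. The solutions of the linear equation converge in $L^2$. The series converges pointwise, by dominated convergence and the uniform bounds~\eqref{eq:N}. In both cases $\widehat f(t,k,\xi-tk)=g(t,k,\xi)$ almost everywhere. Both sides are continuous in $\xi$ for almost every $k$, so $\int f\dd v=\rho_g=\rho$. Thus $f$ is a smooth solution.

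For uniqueness, let $(f,E)$ and $(\widetilde f,\widetilde E)$ be smooth solutions with the same data, and let $u=f-\widetilde f$ and $B=E-\widetilde E$. Then
\[
(\partial_t+v\cdot\nabla_x+\Theta_\hbar[E])u=-\Theta_\hbar[B](\mu+\widetilde f),
\]
and the continuity equation gives $\|\partial_tB\|_{L^2}\lesssim\|\wt v^3u\|_{L^2}$. If $\hbar=0$, Gr\"onwall's lemma applies to $\|\wt v^3u\|_{L^2}+\|B\|_{L^2}$. If $\hbar>0$, we add $\|\wt{\nabla_x}^3u\|_{L^2}$ to this quantity, which then controls $\int u\dd v$ in $H^1$, and so $B$ in $H^2$. By~\eqref{eq:chi}, the derivatives of $\chi_B$ of order at most $3$ are bounded in $L^2_x$ by $C_\hbar\wt\eta\|B\|_{H^2}$. Gr\"onwall's lemma applies again, and $u=0$.

\subsection{Oscillations of the electric field}

Scattering does not follow from the size of $E$ alone. We show that $E$ is a time derivative, up to a smaller remainder.

\begin{lem}\label{lem:osc}
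One can write $\hr=\partial_t\psi+\varrho$, where $\psi$ and $\varrho$ are Fourier transforms of real functions and
\[
|\psi(t,k)|\lesssim\eps\,\frac{r^m}{\Phi(t,k)},\qquad|\varrho(t,k)|\lesssim\eps\,t^{-\kappa(m+1)+\delta/4}\,e^{-ct^\kappa r}.
\]
\end{lem}

\begin{proof}
For $r>r_0$ we take $\psi=0$. For $r\le r_0$, let
\[
\cH=(\partial_t+r)^2H=(\partial_t+r)^2H^\circ+Q[\rho,\rho]+r^2\cT(1+\partial_e)^2N_\hbar[\rho]g .
\]
Insert the three terms of $G$ in~\eqref{eq:resolvent}, and write the result as $\hr=\rho_++\rho_-+\rho^{\mathrm r}$. By the proof of Proposition~\ref{prop:response}, these three functions and $\cH$ are $O(\eps r^m/\Phi)$. We have $\partial_t\rho_\pm=z_\pm\rho_\pm+a_\pm\cH$, so we take
\[
\psi=\frac{\rho_+}{z_+}+\frac{\rho_-}{z_-},\qquad\varrho=\rho^{\mathrm r}-\Bigl(\frac{a_+}{z_+}+\frac{a_-}{z_-}\Bigr)\cH .
\]
Fix $T<\infty$ and let $\Lambda=1+\eps^{-1}\sup t^{\kappa(m+1)}|\varrho(t,k)|$, the supremum being over $t\le T$ and all $k$. We know that $|\varrho|\lesssim\eps e^{-\lambda(t)r}$. Since $\lambda^*=\vartheta\lambda$ and $2\vartheta\kappa(m+1)\le\delta/4$, interpolation gives
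\begin{equation}\label{eq:interp}
|\varrho(s,l)|\lesssim\eps\Lambda^{1-2\vartheta}s^{-\kappa(m+1)+\delta/4}e^{-2\lambda^*(s)|l|}\qquad\text{for }s\le T .
\end{equation}
It thus suffices to prove $\Lambda\lesssim1$. We claim that, for $1\le\tau\le t\le T$ and $r\le r_0$,
\begin{equation}\label{eq:claim}
e^{-b_0r(t-\tau)}|\cH(\tau,k)|\lesssim\eps\Lambda^{1-2\vartheta}\,t^{-\kappa(m+1)} .
\end{equation}
Assume this for the moment. Since $\int_0^\infty|\Gr|e^{b_0rt}\dd t\lesssim1$, the convolution of $\Gr$ with $\cH$ obeys the same bound. The remaining terms of $\rho^{\mathrm r}$ are $O(\eps r^{m+1/2}t^{-1/2}e^{-crt})=O(\eps t^{-m-1})$. For $r>r_0$, $\varrho$ decays faster than any power of $t$. Hence $\Lambda\lesssim\Lambda^{1-2\vartheta}$, which gives $\Lambda\lesssim1$.

We now prove~\eqref{eq:claim}. The first term of $\cH$ is $O(\eps r^2e^{-\sigma_0r\tau})$ and contributes $O(\eps t^{-2})$. For the second we use~\eqref{eq:Q}. It contributes $O(\eps^2t^{-\kappa(2+m)})$ if $\tau\ge t/2$, and $O(\eps^2t^{-\min(m+1,2)})$ otherwise. By~\eqref{eq:exponents}, these bounds suffice.

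For the third term, let $s\le\tau$, $y=s^{\kappa-1}tr$, and
\[
M(s,l)=r^2(1+tr)(1+y)\,\wt l^2|l|^{-1}|k-l|^{m-2}\,e^{-2\lambda^*(s)|l|-\theta^*_\tau(s,k-l,\tau k-sl)} .
\]
By~\eqref{eq:W2}, the exponential is at most $e^{-cs^\kappa|l|-cs^{\kappa-1}\tau r}$. By scaling,
\[
\int\wt l^2|l|^{-1}|k-l|^{m-2}e^{-cs^\kappa|l|}\dd l\lesssim s^{-\kappa m}\bigl(1+(s^\kappa r)^{-1/2}\bigr).
\]
Since $s^\kappa r=ys/t$ and $1+tr\le s^{1-\kappa}(1+y)$, we deduce
\begin{equation}\label{eq:M}
e^{-b_0r(t-\tau)}\int M(s,l)\dd l\lesssim(s/t)^{3/2}s^{1-\kappa(3+m)}(1+y)^4e^{-cy}\lesssim(s/t)^{3/2}s^{-1-\delta}.
\end{equation}
Using~\eqref{eq:gR}, we split $g=g^\flat+g^\sharp$, with $g^\flat=\sum_{R\le t}g_R$. Since $\beta\ge1$,
\[
\|g^\flat\|_2\lesssim\eps,\qquad\|g^\flat\|_3\lesssim\eps\ln(2t),\qquad\|g^\sharp\|_2\lesssim\eps/t\le\eps s^{-\kappa}.
\]
By~\eqref{eq:gap} the starred norms are smaller. In the product $\hr\,g$ which appears in $N_\hbar[\rho]g$, we write
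\[
\hr\,g=\hr\,g^\sharp+\varrho\,g^\flat+\partial_s\psi\,g^\flat .
\]
In the last term we integrate by parts in $s$ at fixed $\xi$. We then apply $r^2(1+\partial_e)^2$ and set $\xi=\tau k$, so that $|\eta|\le tr$. Let us check that all the resulting integrands in $(s,l)$ are bounded by a constant times
\begin{equation}\label{eq:integrand}
\eps^2\Lambda^{1-2\vartheta}\ln(2t)\,s^{-\kappa(m+1)+\delta/4}\,M(s,l).
\end{equation}
For $\varrho\,g^\flat$ this follows from~\eqref{eq:S} and~\eqref{eq:interp}. In the other terms $|\hr|+|\psi|\lesssim\eps s^{-\kappa m}e^{-\lambda(s)|l|}$, so we need to gain a factor $s^{-\kappa}$. For $\hr\,g^\sharp$ it comes from $\|g^\sharp\|_2$. The integration by parts produces
\[
\frac{\mathrm d}{\mathrm ds}\Bigl[S_\hbar(l\cdot\eta)\,g^\flat(s,k-l,\xi-sl)\Bigr]=-(l\cdot k)\,S_\hbar'\,g^\flat-S_\hbar\,l\cdot\nabla_\xi g^\flat+S_\hbar\,\partial_sg^\flat .
\]
In the first term, $r\le s^{-\kappa}(1+tr)$. In the second, $|l|e^{-\lambda(s)|l|/2}\lesssim s^{-\kappa}$, and we use $\|g^\flat\|_3$. In the third, $\partial_sg^\flat=N_\hbar[\rho]g^\flat+\sum_{R\le t}L_\hbar[\rho]\mu_R$. By~\eqref{eq:N}, the starred version of~\eqref{eq:L}, and~\eqref{eq:gap}, we have for $|\alpha|\le2$
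\[
W_2^*\,|\partial_\xi^\alpha\partial_sg^\flat|\lesssim\eps^2s^{\kappa-2}(1+tr)+\eps s^{-\kappa}\sum_{R\le t}R^{1-\beta}\lesssim\eps s^{-\kappa}(1+y)\ln(2t).
\]
This proves the bound~\eqref{eq:integrand}. By~\eqref{eq:M}, the contribution of these terms to the left-hand side of~\eqref{eq:claim} is at most a constant times
\[
\eps^2\Lambda^{1-2\vartheta}\ln(2t)\int_1^t(s/t)^{3/2}s^{-1-3\delta/4-\kappa(m+1)}\dd s\lesssim\eps^2\Lambda^{1-2\vartheta}\,t^{-\kappa(m+1)},
\]
where we used the strict inequality $\kappa(m+1)<3/2$. Finally, by~\eqref{eq:M}, the boundary terms at $s=1$ and $s=\tau$ contribute $O(\eps^2(s/t)^{3/2}s^{-1-\delta-\kappa m})=O(\eps^2t^{-\kappa(m+1)})$. This proves~\eqref{eq:claim}.
\end{proof}

\subsection{Scattering}

We prove~\eqref{eq:main_scat}. By Lemma~\ref{lem:osc}, $E=\partial_tA+E'$, where $A$ and $E'$ are the real gradient fields with $\widehat A=-ik\psi/r^2$ and $\widehat{E'}=-ik\varrho/r^2$. Write $|B|_q=\|\wt k^6\widehat B\|_{L^q}$. Since $\kappa(m+\frac32)\ge1+\frac\delta2$ and $\kappa(m+\frac12)\ge\frac13$, we have
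\begin{equation}\label{eq:table}
\begin{aligned}
|E|_1+|A|_1&\lesssim\eps t^{-1-\delta},&\qquad|\nabla E|_1+|\nabla A|_1+|E'|_1&\lesssim\eps t^{-2-\delta/4},\\
|E|_2+|A|_2&\lesssim\eps t^{-\delta/4},&|\nabla A|_2+|E'|_2&\lesssim\eps t^{-1-\delta/4}.
\end{aligned}
\end{equation}
We omit the index $\hbar$. The function $u=f+\Theta[A]\mu$ solves
\[
(\partial_t+v\cdot\nabla_x+\Theta[E])u=Y:=-\Theta[E']\mu+v\cdot\nabla_x\Theta[A]\mu+\Theta[E]\Theta[A]\mu .
\]
Let $\mathcal D=(\nabla_x,\nabla_x+t^{-1}\nabla_v)$. By~\eqref{eq:Theta} and~\eqref{eq:table}, $\|\wt v\mathcal D^\alpha Y\|_{L^2}\lesssim\eps t^{-1-\delta/4}$ for $|\alpha|\le3$.

We estimate $\mathcal D^\alpha u$ and $v\,\mathcal D^\alpha u$ in $L^2$. Since $t\nabla_x+\nabla_v$ commutes with free transport, commuting $\mathcal D^\alpha$ with $\partial_t+v\cdot\nabla_x$ only adds a nonnegative multiple of $t^{-1}\mathcal D^\alpha u$ to the left-hand side. This term has a favorable sign. The commutator of $\Theta[E]$ with a component of $\mathcal D$ is a component of $\Theta[\nabla E]$, and by~\eqref{eq:Theta}
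\[
\|\wt v\Theta[B]u\|_{L^2}\lesssim t\,\|\wt k\widehat B\|_{L^1}\|\wt v\mathcal Du\|_{L^2}.
\]
The commutator $[v,\Theta[E]]$ has norm $O(|E|_1)$. As $t|\nabla E|_1+|E|_1$ is integrable, Gr\"onwall's lemma gives
\begin{equation}\label{eq:energy}
\sum_{|\alpha|\le3}\bigl(\|\wt v\mathcal D^\alpha u\|_{L^2}+\|\wt v\mathcal D^\alpha f\|_{L^2}\bigr)\lesssim\eps .
\end{equation}

We now remove $\partial_tA$ by the unitary change of gauge $\widetilde u=e^{\Theta[A]}u$. It satisfies
\[
(\partial_t+v\cdot\nabla_x)\widetilde u=e^{\Theta[A]}\bigl(Y-\Theta[E']u\bigr)+\bigl[v\cdot\nabla_x,e^{\Theta[A]}\bigr]u .
\]
In the variables $(x,\eta)$, the last commutator is $[i\nabla_\eta\cdot\nabla_x,e^{i\chi_A}]$. By~\eqref{eq:chi},
\[
|\nabla_\eta\chi_A|\lesssim|A|_1,\qquad|\nabla_x\chi_A|\lesssim|\eta|\,|\nabla A|_1,\qquad|\nabla_x\nabla_\eta\chi_A|\lesssim|\nabla A|_1 .
\]
By~\eqref{eq:energy}, the commutator term is therefore $O(\eps|A|_1+\eps t|\nabla A|_1)$ in $L^2$. The whole right-hand side is thus $O(\eps t^{-1-\delta/4})$, and $\widetilde u(t,x+tv,v)$ converges in $L^2$ at the rate $\eps t^{-\delta/4}$. Finally,
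\[
\|\widetilde u-f\|_{L^2}\le\|\Theta[A]u\|_{L^2}+\|\Theta[A]\mu\|_{L^2}\lesssim\eps t|A|_1+|A|_2\lesssim\eps t^{-\delta/4}.
\]
This proves~\eqref{eq:main_scat} with $c=\delta/4$, and completes the proof of Theorem~\ref{thm:damping}.\qed

\subsection{The semiclassical limit}

We prove Theorem~\ref{thm:limit}. Fix $T<\infty$. For $|\alpha|\le j$, Taylor's formula gives
\[
|\partial_\xi^\alpha(S_\hbar-S_0)(l\cdot\eta)|\lesssim\hbar^2|l|^2\wt\eta^2\cdot|l|\wt l^j\wt\eta .
\]
This is~\eqref{eq:S} with the extra factor $\hbar^2|l|^2\wt\eta^2$. The variable $\eta$ is unchanged by the shift $(k,\xi)\to(k-l,\xi-sl)$. Hence, by~\eqref{eq:gap}, the extra factor costs $\hbar^2s^{2-4\kappa}$ when we pass from the unstarred norms to the starred ones. Moreover $2-4\kappa\le p$, because $\kappa>1/2$ if $m\le1$ and $\kappa>2/5$ if $m=2$. The proof of Lemma~\ref{lem:N} then gives
\[
[(N_\hbar-N_0)[\rho]g]^*_\cB\lesssim\hbar^2T^p\,\|\rho\|\,\|g\|_\cB .
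\]
Similarly, $\sinc(\hbar k\cdot\eta/2)-1$ and its $\eta$ derivatives up to order $5$ are $O(\hbar^2\wt k^5\wt\eta^2)$. By~\eqref{eq:gap} and the proof of Lemma~\ref{lem:L},
\[
\|\cI(L_\hbar-L_0)[\rho]\mu\|^*_\cB\lesssim\hbar^2\|\rho\| .
\]

Let $g_\hbar$ and $g_0$ be the profiles which Proposition~\ref{prop:transport} associates with the same pair $(\rho_0,f_0^\init)$, for the Planck constants $\hbar$ and $0$. Then
\[
(1-\cI N_\hbar[\rho_0])(g_\hbar-g_0)=\cI(L_\hbar-L_0)[\rho_0]\mu+\cI(N_\hbar-N_0)[\rho_0]g_0 .
\]
It follows that $\|g_\hbar-g_0\|^*_\cB$ and $[N_\hbar[\rho_0]g_\hbar-N_0[\rho_0]g_0]^*_\cB$ are $O(\eps\hbar^2T^p)$. By Lemma~\ref{lem:Green}(3) and~\eqref{eq:ratio}, we also have $\|(\cR_\hbar-\cR_0)H\|^*\lesssim\hbar^2\|\cR_0H\|^*$ for every $H$. Since $H^\circ$, $Q$, $\cJ$ and $\widetilde\cT$ do not depend on $\hbar$, Proposition~\ref{prop:response} yields
\[
\|\cF_\hbar(\rho_0,f_0^\init)-\cF_0(\rho_0,f_0^\init)\|^*\lesssim\eps\hbar^2T^p .
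\]
Together with the starred version of~\eqref{eq:Lipschitz}, this gives
\[
\|\rho_\hbar-\rho_0\|^*\lesssim\Delta_\hbar T^p+\eps\,\|\rho_\hbar-\rho_0\|^* .
\]
The last term is absorbed for small $\eps_0$, and taking $T=t$ proves~\eqref{eq:limit_rho}. Integrating in $k$ gives~\eqref{eq:limit_E}, since $(2+m)/\beta-p\ge6/5$.

It remains to compare the Wigner transforms. We have
\begin{multline*}
(\partial_t+v\cdot\nabla_x+\Theta_\hbar[E_\hbar])(f_\hbar-f_0)\\
=-\Theta_\hbar[E_\hbar-E_0](\mu+f_0)-(\Theta_\hbar-\Theta_0)[E_0](\mu+f_0).
\end{multline*}
By~\eqref{eq:energy}, $\|\nabla_v^nf_0\|_{L^2}\lesssim\eps t^n$ for $n\le3$. A second-order Taylor expansion in~\eqref{eq:Theta} shows that the $L^2$ norm of the right-hand side is at most a constant times
\[
|E_\hbar-E_0|_2+t\,|E_\hbar-E_0|_1+\hbar^2\bigl(|E_0|_2+t^3|\nabla E_0|_1\bigr)\lesssim\Delta_\hbar\,t,
\]
where we used~\eqref{eq:limit_rho} and~\eqref{eq:table}. Hence $\|f_\hbar(t)-f_0(t)\|_{L^2}\lesssim\Delta_\hbar t^2$. For $t\ge T$, the scattering estimate for the two solutions gives
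\[
\|f_\hbar(t)-f_0(t)\|_{L^2}\lesssim\Delta_\hbar T^2+T^{-\delta/4}.
\]
We may assume $0<\Delta_\hbar\le1$, and we choose $T=\Delta_\hbar^{-4/(8+\delta)}$. This proves the first bound in~\eqref{eq:limit_f} with $c=\delta/(8+\delta)$. The second follows by letting $t\to\infty$.\qed

\begin{thebibliography}{99}

\bibitem{BMM16} J.~Bedrossian, N.~Masmoudi, and C.~Mouhot. Landau damping: paraproducts and Gevrey regularity. \emph{Ann. PDE}, 2:4, 2016.

\bibitem{BMM18} J.~Bedrossian, N.~Masmoudi, and C.~Mouhot. Landau damping in finite regularity for unconfined systems with screened interactions. \emph{Comm. Pure Appl. Math.}, 71:537--576, 2018.

\bibitem{BMM22} J.~Bedrossian, N.~Masmoudi, and C.~Mouhot. Linearized wave-damping structure of Vlasov--Poisson in $\R^3$. \emph{SIAM J. Math. Anal.}, 54:4379--4406, 2022.

\bibitem{BGLN} D.~Bian, E.~Grenier, L.~Lafleche, and Q.-H.~Nguyen. Quantum Landau damping with Coulomb repulsion in the whole space. arXiv:2609.02040, 2026.

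\bibitem{BHS} A.~Borie, S.~Hadama, and J.~Sabin. Scattering for the positive density Hartree equation. arXiv:2504.19552, 2025.

\bibitem{GNR} E.~Grenier, T.~T.~Nguyen, and I.~Rodnianski. Landau damping for analytic and Gevrey data. \emph{Math. Res. Lett.}, 28:1679--1702, 2021.

\bibitem{HNR1} D.~Han-Kwan, T.~T.~Nguyen, and F.~Rousset. Asymptotic stability of equilibria for screened Vlasov--Poisson systems via pointwise dispersive estimates. \emph{Ann. PDE}, 7:18, 2021.

\bibitem{HNR2} D.~Han-Kwan, T.~T.~Nguyen, and F.~Rousset. On the linearized Vlasov--Poisson system on the whole space around stable homogeneous equilibria. \emph{Comm. Math. Phys.}, 387:1405--1440, 2021.

\bibitem{IN} A.~D.~Ionescu and Q.-H.~Nguyen. Nonlinear Landau damping for the unconfined Vlasov--Poisson system in 2D. arXiv:2609.28251, 2026.

\bibitem{IPWW23} A.~D.~Ionescu, B.~Pausader, X.~Wang, and K.~Widmayer. On the stability of homogeneous equilibria in the Vlasov--Poisson system on $\R^3$. \emph{Class. Quantum Grav.}, 40:185007, 2023.

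\bibitem{IPWW24} A.~D.~Ionescu, B.~Pausader, X.~Wang, and K.~Widmayer. Nonlinear Landau damping for the Vlasov--Poisson system in $\R^3$: the Poisson equilibrium. \emph{Ann. PDE}, 10:2, 2024.

\bibitem{La} L.~D.~Landau. On the vibrations of the electronic plasma. \emph{J. Phys. USSR}, 10:25--34, 1946.

\bibitem{LS14} M.~Lewin and J.~Sabin. The Hartree equation for infinitely many particles, II: Dispersion and scattering in 2D. \emph{Anal. PDE}, 7:1339--1363, 2014.

\bibitem{LS20} M.~Lewin and J.~Sabin. The Hartree and Vlasov equations at positive density. \emph{Comm. Partial Differential Equations}, 45:1702--1754, 2020.

\bibitem{LP} P.-L.~Lions and T.~Paul. Sur les mesures de Wigner. \emph{Rev. Mat. Iberoamericana}, 9:553--618, 1993.

\bibitem{MV} C.~Mouhot and C.~Villani. On Landau damping. \emph{Acta Math.}, 207:29--201, 2011.

\bibitem{NWZ} Q.-H.~Nguyen, D.~Wei, and Z.~Zhang. A new proof of nonlinear Landau damping for the 3D Vlasov--Poisson system near Poisson equilibrium. arXiv:2411.18408, 2024.

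\bibitem{NY} T.~T.~Nguyen and C.~You. Plasmons for the Hartree equations with Coulomb interaction. arXiv:2306.03800, 2023.

\bibitem{Sm1} M.~Smith. Phase mixing for the Hartree equation and Landau damping in the semiclassical limit. arXiv:2412.14842, 2024.

\bibitem{Sm2} M.~Smith. The semiclassical limit from Hartree to Vlasov at positive density: strong uniform-in-time convergence and scattering. arXiv:2607.22490, 2026.

\bibitem{Yo} C.~You. Phase mixing estimates for the nonlinear Hartree equation of infinite rank. arXiv:2408.15972, 2024.

\end{thebibliography}

\end{document}
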